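\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\W}{\mathcal W}\newcommand{\Z}{\mathcal Z}\newcommand{\Q}{\mathcal Q}
\newcommand{\Y}{\mathcal Y}\newcommand{\K}{\mathcal K}\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}\newcommand{\Oi}{\mathcal O_\infty}\newcommand{\Ot}{\mathcal O_2}
\newcommand{\id}{\operatorname{id}}\newcommand{\ch}{\operatorname{ch}}
\newcommand{\eps}{\varepsilon}\newcommand{\ox}{\otimes}
\newtheorem{thm}{Theorem}[section]\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmi}{Theorem}\renewcommand{\thethmi}{\Alph{thmi}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}\newtheorem{ex}[thm]{Example}
\newtheorem{defii}[thmi]{Definition}

\title{Classification of C*-dynamical systems by Kasparov theory and traces}
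\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a second-countable, locally compact group. We classify equivariantly $\Z$-stable $G$-actions of finite Rokhlin dimension on separable, stable, nuclear C*-algebras up to cocycle conjugacy. The algebras may have arbitrary ideals and traces, and no universal coefficient theorem is assumed. The invariant consists of the action on the trace cone, the ideal-related $KK^G$-class, and a Chern character that pairs them. The proof rests on a cancellation theorem, valid without nuclearity or amenability, which recovers a $\Z$-stable action from its tensor product with an extension of $\Oi$ by the Razak--Jacelon algebra.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Gabe and Szab\'o \cite{GS} proved that equivariant Kasparov theory classifies amenable, isometrically shift-absorbing actions of a locally compact group on stable Kirchberg algebras. Their theorem asks that the algebra be simple and have no traces. This article gives a classification that needs neither restriction.

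We begin with a special case whose invariant is easy to state. Let $T(A)$ be the topological cone of lower semicontinuous $[0,\infty]$-valued traces on $A$ \cite{ERS}. Ideals correspond to $\{0,\infty\}$-valued traces, so an isomorphism $T(B)\cong T(A)$ identifies the primitive ideal spaces of $A$ and $B$ with one space $X$. Let $\Z_0$ be the stably projectionless monotracial analogue of the Jiang--Su algebra $\Z$ \cite{GL}.

\begin{thmi}\label{A}
Let $\alpha:G\curvearrowright A$ and $\beta:G\curvearrowright B$ be actions of finite Rokhlin dimension on separable, stable, nuclear C*-algebras. Then $\alpha\ox\id_{\Z_0}$ and $\beta\ox\id_{\Z_0}$ are cocycle conjugate if and only if there is an equivariant isomorphism $T(B)\cong T(A)$ over which $\alpha$ and $\beta$ are $KK^G(X)$-equivalent.
\end{thmi}

Earlier work treats traces, ideals and general groups in various combinations. On unital simple stably finite algebras, strongly outer amenable actions of countable groups with the Haagerup property are classified in \cite{SO}. Pagliero and Szab\'o \cite{PS} allow ideals and locally compact groups, but assume equivariant $\Ot$-stability, which removes both traces and $K$-theory. Szab\'o \cite{SzR} classified Rokhlin flows on $\Oi$-stable algebras and on simple $KK$-contractible ones. Without a group, there are Kirchberg's classification of $\Oi$-stable algebras (see \cite{G24}), the classification of simple $\Z$-stable algebras (see \cite{CGSTW}), and rigidity theorems for simple algebras that avoid the UCT \cite{Sch,CDS}. A recent preprint of OpenAI \cite{OAI} shows that $T(A)$ determines $A\ox\W\ox\K$, where $\W$ is the Razak--Jacelon algebra.

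Our dynamical hypothesis extends Rokhlin dimension \cite{HWZ,Gar,HSWW} to all locally compact groups. Write $F(B)$ for the continuous central sequence algebra of an action $\beta:G\curvearrowright B$, and $\lambda$ for left translation.

\begin{defii}
A \emph{tower} is a completely positive contractive order zero map $E:C_b(G)\to F(B)$ that factors through restriction to a compact subset of $G$. Given a compact set $K\subseteq G$ and $\eps>0$, it is a \emph{$(K,\eps)$-tower} if $\|\beta_g\circ E-E\circ\lambda_g\|\le\eps$ for all $g\in K$. The action has \emph{finite Rokhlin dimension} if there is $d$ such that, for all $(K,\eps)$, there are $(K,\eps)$-towers $E_0,\dots,E_d$ with $\|1-\sum_iE_i(1)\|\le\eps$.
\end{defii}

We only need this property for $\beta\ox\id_\W$, which inherits it from $\beta$. In that form it holds for the actions classified in \cite{GS} whenever $G$ is exact. It also holds for actions of compact groups, $\mathbb Z^k$ and $\mathbb R^k$ that have finite Rokhlin dimension in the usual sense; see Example~\ref{examples}.

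In general, $K$-theory has to be paired with traces. Every action on a stable algebra is cocycle conjugate to a \emph{$G$-stable} one, meaning one that is conjugate to its tensor product with $\operatorname{Ad}(\lambda^{\oplus\infty})$ on $\K(L^2(G)^{\oplus\infty})$. We make this replacement before forming the invariant.

\begin{defii}\label{chern}
For an action on $E$, let $\mathcal C(E)$ be the quotient by $E$ of the algebra of multipliers with norm-continuous orbit map. For $U\subseteq X$ open, let $\T_\alpha(U)$ be the closed ideal of $\mathcal C(A\ox\W)$ generated by $A(U)\ox1$, and put $\T_\alpha=\T_\alpha(X)$. The \emph{Chern character} $\ch_\alpha\in KK^G(X;A,\T_\alpha)$ is the class of $a\mapsto a\ox1$.
\end{defii}

For trivial $G$ and $A=\K$, this induces the inclusion $\mathbb Z\subset\mathbb R=K_0(\M(\W)/\W)$. We shall see that $\T_\alpha$ depends only on the action on $T(A)$. An equivariant isomorphism $\gamma:T(B)\to T(A)$ carries $\ch_\alpha$ to a well-defined class $\gamma_*\ch_\alpha\in KK^G(X;A,\T_\beta)$. Our main result is the following; Theorem~\ref{main} has the full statement and a unital version.

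\begin{thmi}\label{D}
Let $\alpha:G\curvearrowright A$ and $\beta:G\curvearrowright B$ be equivariantly $\Z$-stable actions on separable, stable, nuclear C*-algebras. Suppose that $\alpha\ox\id_\W$ and $\beta\ox\id_\W$ have finite Rokhlin dimension. Then $\alpha$ and $\beta$ are cocycle conjugate if and only if there are an equivariant isomorphism $\gamma:T(B)\to T(A)$ and an invertible $\kappa\in KK^G(X;A,B)$ such that
\[
\gamma_*\ch_\alpha=\kappa\ox\ch_\beta .
\]
\end{thmi}

The proof separates the tracial and the $K$-theoretic problem and then glues the solutions. The corona of $\W$ contains a unital copy of $\Oi$. Its preimage in $\M(\W)$ is an extension
\[
0\longrightarrow\W\longrightarrow\Y\longrightarrow\Oi\longrightarrow0 .
\]
In $A\ox\Y$, traces determine the ideal, Kasparov theory determines the quotient, and the Chern character is the class of the Busby invariant. The main new ingredient is that $\Y$ can be cancelled.

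\begin{thmi}\label{E}
Let $\alpha$ and $\beta$ be equivariantly $\Z$-stable actions on separable stable C*-algebras $A$ and $B$. If some cocycle conjugacy from $\alpha\ox\id_\Y$ to $\beta\ox\id_\Y$ maps $A\ox\W$ onto $B\ox\W$, then $\alpha$ and $\beta$ are cocycle conjugate.
\end{thmi}

Recovering a $\Z$-stable algebra from two stabilizations is an idea of Winter \cite{Win}, who used UHF algebras. Extensions by $\W$ were studied by Lin and Ng \cite{LN}. Theorem~\ref{D} uses two recent preprints: the non-equivariant theorem of \cite{OAI} and Szab\'o's $KK$-uniqueness theorem \cite{Sz26}. We do not determine the range of the invariant, and we do not compute $KK^G(X;A,\T_\beta)$ in general.

Section~1 collects conventions and quoted results. Section~2 proves Theorem~\ref{E}. Section~3 develops towers. Sections~4 and~5 treat the ideal and the quotient of $A\ox\Y$. Section~6 proves Theorems~\ref{A} and~\ref{D} and derives some consequences.

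\section{Preliminaries}

\begin{nota}
We use the language of cocycle morphisms and the sequence algebras $B_{\infty,\beta}\subseteq B_\infty$ as in \cite[Section 1]{GS}. Thus $F(B)=(B_{\infty,\beta}\cap B')/(B_{\infty,\beta}\cap B^\perp)$. Induced actions keep the name of the original one. The algebras $\Z,\Z_0,\W,\Y,\Ot,\Oi,\K$ and the universal UHF algebra $\Q$ carry the trivial action. We write $q_\lambda\in\Q$ for a projection of trace $\lambda$, and fix a positive contraction $k\in\Q$ whose distribution is Lebesgue measure on $[0,1]$.
\end{nota}

\begin{rem}\label{straighten}
Let $A,B$ be separable and $G$-stable, and let $(\varphi,\mathbf u):A\to B$ be a cocycle morphism with full image. The module $\overline{\varphi(A)B}$, with the action $\mathbf u_g\beta_g$, is full and has the form $L^2(G)^{\oplus\infty}\ox H$. By \cite{MP} it is equivariantly isomorphic to $B$. This turns $(\varphi,\mathbf u)$ into a non-degenerate equivariant homomorphism with the same Kasparov class and the same effect on traces. We call this \emph{straightening}. Cocycle conjugacies and equivariant Morita equivalences straighten to conjugacies.
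\end{rem}

\begin{defi}
Let $\varphi,\psi:A\to B$ be equivariant homomorphisms, with $A$ separable. Write $\varphi\approx\psi$ if there are contractions $v_n\in B$ with
\[
v_n^*\varphi(a)v_n\to\psi(a),\qquad v_n\psi(a)v_n^*\to\varphi(a),\qquad \max_{g\in K}\|\beta_g(v_n)-v_n\|\to0
\]
for all $a\in A$ and all compact $K\subseteq G$. If there is a norm-continuous path with these properties, the maps are \emph{asymptotically equivalent}. They are \emph{plainly equivalent} if $\varphi\approx\psi$ after forgetting the actions.
\end{defi}

\begin{rem}\label{intertwine}
Suppose $B$ is $G$-stable. Choose invariant isometries $r_1,r_2\in\M(B)$ with orthogonal ranges and with $r_1$ strictly close to $1$. Put $x=r_2v_nr_1^*$ and $y=r_1v_nv_n^*r_2^*$. Then $v_n$ can be replaced by the almost invariant unitary $e^{\pi(y-y^*)/2}e^{\pi(x-x^*)/2}\in1+B$. The same applies to paths, and to maps into $B_{\infty,\beta}$, where a diagonal argument makes the equivalence exact. For separable $G$-stable algebras, the intertwining theorems of \cite{Sz21} and straightening therefore give the following.
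\begin{enumerate}
\item If $\varphi:A\to B$ and $\psi:B\to A$ are non-degenerate and equivariant, with $\psi\varphi\approx\id$ and $\varphi\psi\approx\id$, then $\varphi$ is plainly equivalent to a conjugacy. If both equivalences are asymptotic, the conjugacy can be chosen with the Kasparov class of $\varphi$; see \cite[Theorem 6.1]{GS}.
\item Let $\theta:A\to B_{\infty,\beta}$ be equivariant, with $\theta\approx\theta'$ for each reindexing $\theta'$ of $\theta$. Then $\theta$ is unitarily equivalent to a cocycle morphism into $B$ \cite[Theorem 4.10]{Sz21}.
\end{enumerate}
\end{rem}

\begin{rem}\label{KK}
Let $A$ and $D$ be separable $G$-algebras with ideals $A(U)$ and $D(U)$, indexed equivariantly by the open subsets of a $G$-space $X$. The group $KK^G(X;A,D)$ is formed from the cycles whose modules satisfy $\langle\xi,A(U)\xi\rangle\subseteq D(U)$. This condition passes to sums, submodules and interior tensor products, so the Kasparov product and the Cuntz--Thomsen picture are available. For non-separable $D$ we take the limit over separable invariant subalgebras. A homomorphism $\varphi$ is \emph{$X$-full} if $\varphi(A(U))$ generates $D(U)$ for every $U$.

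Suppose $D\cong D\ox\K$ equivariantly. The cocycle representations $A\to\M(D)$ with the above property form an eligible set $\mathfrak C$ in the sense of \cite{Sz26}. Theorem C of that paper says that two absorbing elements of $\mathfrak C$ which form an anchored Cuntz pair of class zero are strongly asymptotically unitarily equivalent. A pair with equal cocycles is anchored.
\end{rem}

\begin{rem}\label{Wfacts}
The algebra $\W$ is simple, nuclear and $KK$-contractible, with stable rank one and strict comparison. It has a unique tracial state $\tau$ and no unbounded densely finite trace. We use the following facts from \cite{Jac,R12,EGLN,KK,LN}.
\begin{enumerate}
\item[(W1)] The tensor product of $\W$ with any of $M_n$, $\Q$, $\Z$, $\Z_0$, $\W$ is isomorphic to $\W$. Also $\W\ox\Oi\cong\Ot\ox\K$.
\item[(W2)] Endomorphisms of $\W$, or of $\W\ox\K$, that scale the trace by the same finite factor are approximately unitarily equivalent.
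\item[(W3)] There is a continuous action $(\sigma_t)_{t>0}$ of the multiplicative group on $\W\ox\K$ such that $\sigma_t$ scales the trace by $t$.
\item[(W4)] $\M(\W)/\W$ is simple and purely infinite, and $\tau$ induces an isomorphism $K_0(\M(\W))\cong\mathbb R$.
\end{enumerate}
We also use comparison in a unital $\Q$-stable algebra: if $b$ is full and $d(a)<d(b)$ for all normalized lower semicontinuous dimension functions $d$, then $a\precsim b$; see \cite[Section 6]{ERS}. Finally, $T(A\ox\W)$ is canonically identified with $T(A)$.
\end{rem}

The next statement combines Theorem 1.1 of \cite{OAI}, the refinement stated after it, and the norm uniqueness theorem of that paper for constant maps.

\begin{thm}[\cite{OAI}]\label{plain}
Let $A$ and $B$ be separable, stable and nuclear. Every isomorphism $\gamma:T(B)\to T(A)$ is induced by an isomorphism $A\ox\W\to B\ox\W$. Any two homomorphisms $A\ox\W\to B\ox\W$ that induce $\gamma$ are approximately unitarily equivalent.
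\end{thm}

\section{A cancellation theorem}

No group appears in this section until Theorem~\ref{cancel}. For a C*-algebra $C$, let $\mathcal S(C)$ be the set of homomorphisms $\W\ox\K\to C\ox\K$ modulo $\approx$. A homomorphism $\W\to C$ defines an element by stabilization. Cuntz sum makes $\mathcal S(C)$ a monoid, and we write $x\le y$ if $y=x+z$ for some $z$. Put $tx=x\circ\sigma_t$. By (W2), $sx+tx=(s+t)x$.

\begin{lem}\label{squeeze}
If $\lambda x\le y$ and $\lambda y\le x$ for all rational $\lambda\in(0,1)$, then $x=y$.
\end{lem}

\begin{proof}
Fix a dense sequence $(w_l)$ in the unit ball of $\W\ox\K$. Define a metric on $\mathcal S(C)$ by
\[
d(x,y)=\inf_u\max_l2^{-l}\|ux(w_l)u^*-y(w_l)\|,
\]
where $u$ runs through the unitary multipliers. It satisfies $d(x+x',y+y')\le\max\{d(x,y),d(x',y')\}$. Moreover $d(sx,tx)\le\delta(s/t)$, where $\delta(t)=\max_l2^{-l}\|\sigma_t(w_l)-w_l\|$ does not depend on $x$ and tends to $0$ as $t\to1$.

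Write $y=\lambda x+z$ and $x=\lambda y+z'$, and put $c_n=\sum_{i<n}\lambda^{2i}$. Repeated substitution gives
\[
x=\lambda^{2n}x+\lambda c_nz+c_nz',\qquad y=\lambda^{2n+1}x+c_{n+1}z+\lambda c_nz'.
\]
Comparing summands and letting $n\to\infty$ yields $d(x,y)\le\max\{\delta(\lambda),\delta(1/\lambda)\}$. Now let $\lambda\to1$.
\end{proof}

Call projections $p,q\in D$ \emph{almost equivalent} if $p\ox q_\lambda\precsim q\ox1$ and $q\ox q_\lambda\precsim p\ox1$ in $D\ox\Q$ for all rational $\lambda<1$. By (W1) and (W2), the map $w\mapsto1_\Q\ox w$ is approximately unitarily equivalent to an isomorphism $\W\to\Q\ox\W$, and $w\mapsto q_\lambda\ox w$ represents $\lambda$ times its class. Hence the lemma gives:

\begin{cor}\label{almost}
If $p,q\in D$ are almost equivalent, then $p\ox\id_\W\approx q\ox\id_\W$ as maps $\W\to D\ox\W$.
\end{cor}

The use of nilpotents below follows Robert \cite{R16}.

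\begin{lem}\label{nilpotent}
Every element of $C\ox\W$ is a limit of products $(t+n_1)(t+n_2)$, where $t>0$ and $n_1,n_2\in C\ox\W$ are nilpotent. Consequently, $\approx$ implies approximate unitary equivalence for maps into $C\ox\W$.
\end{lem}

\begin{proof}
Let $s\in M_{n+1}$ be the nilpotent shift. The map $w\mapsto w\ox s^*s$ scales the normalized trace by $n/(n+1)$. By (W2), (W3) and stable rank one, there are isomorphisms $\iota_n:\W\ox M_{n+1}\to\W$ with $\iota_n(w\ox s^*s)\to w$ for all $w$. If $x=x_1x_2\in C\ox\W$, then $x\ox s^*s=(x_1\ox s^*)(x_2\ox s)$ is a product of two nilpotents. This proves the first claim. For the second, approximate the implementing contractions by invertibles and take unitary parts.
\end{proof}

Using (W4), fix a unital copy of $\Oi$ in $\M(\W)/\W$, and let $\Y\subseteq\M(\W)$ be its preimage. Then $\Y$ is separable and nuclear, its only tracial state is faithful, and $\mathbb C\subset\Y$ is a $KK$-equivalence. The existence theorem for unital embeddings \cite[Theorem B]{CGSTW} provides a unital embedding $j:\Y\to\Z$, which we fix.

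\begin{prop}\label{uniqueY}
Let $D$ be a unital C*-algebra and $\rho:\Y\to D$ a unital homomorphism such that $\rho(\W)$ is full. Then $\rho\ox1$ and $1\ox j$ are approximately unitarily equivalent as maps into $D\ox\Z$.
\end{prop}

\begin{proof}
\emph{Step 1: the ideal.} Let $\nu:\W\to\Q$ be a trace-preserving embedding. By (W1) and (W2), there are isomorphisms $\chi_n:\Q\ox\W\to\W\ox\W$, all unitarily equivalent, with $\chi_n(\nu(w')\ox w)\to w'\ox w$. Put $\mu=\chi_1(1\ox\cdot)$ and $D'=D\ox\Q$. Composing $(\chi_n)$ with $\rho\ox\id$ gives a homomorphism
\[
\Xi:\Q\ox\W\to(D'\ox\W)_\infty,\qquad\Xi(\nu(w')\ox w)=\rho(w')\ox w .
\]
We compare $x(w)=1\ox w$ with $y(w)=\Xi(1\ox w)$. Fix a rational $\lambda<1$.

Choose $q_\lambda$ in the hereditary subalgebra generated by $\nu(\W)$. The displayed formula gives $x(w)\Xi(q_\lambda\ox w')=\Xi(q_\lambda\ox ww')$. So $\Xi(q_\lambda\ox\cdot)$ is a direct summand of $x$, and $\lambda y\le x$.

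Every normalized $2$-quasitrace on $D'$ restricts to the unique trace on $\Y$ \cite{Haa}. It therefore gives rank one to $\rho(e)$, where $e\in\W$ is strictly positive. As $\rho(e)$ is full, comparison yields a projection $p\sim1\ox q_\lambda$ in the hereditary subalgebra of $D'$ generated by $\rho(\W)$. The displayed formula gives $y(w)(p\ox w')=p\ox ww'$. Hence $\lambda x\le y$.

Lemma~\ref{squeeze} gives $x\approx y$. After absorbing $\Q$ into $\W$ and applying Lemma~\ref{nilpotent}, we find that $(\rho\ox\id)\mu$ and $1\ox\id_\W$ are approximately unitarily equivalent in $D\ox\W$. Now apply $\id\ox j$. By (W2), $(\id\ox j)\mu$ is approximately unitarily equivalent to $\id_\W\ox1_\Z$. So $\rho\ox1$ and $1\ox j$ are approximately unitarily equivalent on $\W$.

\emph{Step 2: the quotient.} After conjugating in $(D\ox\Z)_\infty$, we have two unital embeddings $\rho_0,\rho_1$ of $\Y$ that agree on $\W$. The algebra $C$ generated by their images contains $\W$ as an ideal. The resulting map $r:C\to\M(\W)$ satisfies $r\rho_i=\id_\Y$. Thus $C$ is the pullback of $\Y\to\Oi$ and $\bar r:C/\W\to\Oi$.

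The induced unital maps $\bar\rho_i:\Oi\to C/\W$ have the same $KK$-class. By \cite[Theorem B]{G24}, there are unitaries $u_n$ with $\operatorname{Ad}(u_n)\bar\rho_0\to\bar\rho_1$. Then $(\bar r(u_n))$ is a central sequence in $\Oi$. Replacing $u_n$ by $u_n\bar\rho_0(\bar r(u_n))^*$, we may assume $\bar r(u_n)=1$. The unitaries $(1,u_n)\in C$ conjugate $\rho_0$ to $\rho_1$ in the limit.
\end{proof}

The next lemma is a version of property (SI) of Matui and Sato \cite{MS}.

\begin{lem}\label{SI}
There are contractions $z_{1,n},z_{2,n}\in\overline{j(\W)\Z}$ that asymptotically commute with $j(\Y)$ and satisfy $z_{1,n}^*z_{1,n}+z_{2,n}^*z_{2,n}\to1$.
\end{lem}

\begin{proof}
Regard $\Y$ as a subalgebra of $\Z$. Let $(e_n)$ be an approximate unit of $\W$ that is quasicentral for $\Y$, with $e_{n+1}e_n=e_n$. Choose $m(n)$ so that $f_n=e_{m(n)}-e_n$ acts as a unit on a non-zero $b_n\in\W_+$. By strict comparison, $1-e_{l(n)}\precsim b_n$ in $\Z$ for some $l(n)\ge n$. Put $f=(f_n)$ and $e=(e_{l(n)})$ in $\Z_\infty$. We obtain $r\in\Z_\infty$ with $r^*r=1-e$ and $fr=r$. Both $f$ and $1-e$ commute with $\Y$ and annihilate $\W$. Hence $yr$ and $ry$ depend only on the image $\bar y\in\Oi$ of $y\in\Y$.

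Approximate the identity of $\Oi$ on a finite set by $\psi\varphi$, where $\varphi:\Oi\to M_N$ and $\psi:M_N\to\Oi$ are unital and completely positive. By proper infiniteness, $\psi(e_{il})=c_i^*c_l$ for some $c_i\in\Oi$. By \cite[Proposition 1.4]{KP}, applied in $M_N(\Oi)$, there are $d_i\in\Oi$ with $d_i^*ad_l$ as close as we like to $\varphi(a)_{il}1$ on the finite set. For $s=\sum_id_irc_i$, the element $s^*ys$ is then close to $\psi\varphi(\bar y)(1-e)$, and hence to $y(1-e)$.

A diagonal argument gives $s\in\Z_\infty$ with $fs=s$ and $s^*ys=y(1-e)$ for all $y\in\Y$. Expanding $(ys-sy)^*(ys-sy)$ shows that $s$ commutes with $\Y$. Take representatives of $e^{1/2}$ and of $fs$.
\end{proof}

By straightening, the following implies Theorem~\ref{E}.

\begin{thm}\label{cancel}
Let $A$ and $B$ be separable, $G$-stable and equivariantly $\Z$-stable. Let $\Phi:A\ox\Y\to B\ox\Y$ be a conjugacy with $\Phi(A\ox\W)=B\ox\W$. Then
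\[
\varphi:A\to B\ox\Z,\qquad\varphi(a)=(\id\ox j)\Phi(a\ox1),
\]
is plainly equivalent to a conjugacy.
\end{thm}

\begin{proof}
Put $\Psi=(\id\ox j)\Phi^{-1}:B\ox\Y\to A\ox\Z$ and $\psi=\Psi(\cdot\ox1)$. Consider the bounded sequences of invariant multipliers of $A\ox\Z$ that asymptotically commute with $\psi(B)$. Let $D$ be their quotient by the sequences that asymptotically annihilate $\psi(B)$. We claim that the unital homomorphism $\rho:\Y\to D$, $\rho(y)=\Psi(1\ox y)$, is full on $\W$.

Since $\psi(B)\subseteq A\ox j(\Y)$, Lemma~\ref{SI} gives elements $z_i=(1\ox z_{i,n})\in D$ with $z_1^*z_1+z_2^*z_2=1$. As $\Psi(B\ox\W)=A\ox j(\W)$, each $(1\ox z_{i,n})\psi(b)$ lies in the closed right ideal generated by $\Psi(B\ox\W)$. So there are positive contractions $e_n\in\W$ such that the sequence $(\Psi(1\ox e_n))$ is a left unit for $z_1$ and $z_2$ in $D$.

Fix $w_0\in\W_+$ that acts as a unit on an element of rank greater than $1/2$. By strict comparison, there are contractions $r_{1,n},r_{2,n}\in\W$ with $\|\sum_lr_{l,n}^*w_0r_{l,n}-e_n\|\to0$. The elements $r_l=(\Psi(1\ox r_{l,n}))\in D$ satisfy
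\[
\sum_{i,l}z_i^*r_l^*\rho(w_0)r_lz_i=1 .
\]
This proves the claim.

Since $\Psi(b\ox y)=\psi(b)\Psi(1\ox y)$, Proposition~\ref{uniqueY} gives $\psi\ox j\approx\Psi\ox1_\Z$. Therefore
\[
(\psi\ox\id_\Z)\varphi=(\psi\ox j)\Phi(\cdot\ox1)\approx\Psi\Phi(\cdot\ox1)\ox1=\id_A\ox1\ox1 .
\]
By symmetry, $(\varphi\ox\id_\Z)\psi\approx\id_B\ox1\ox1$. Equivariant $\Z$-stability provides conjugacies $\xi_A\approx\id_A\ox1_\Z$ and $\xi_B\approx\id_B\ox1_\Z$ \cite[Theorem 5.6]{Sz21}. Then $\xi_B^{-1}\varphi$ and $\xi_A^{-1}\psi$ are mutually inverse up to $\approx$, and Remark~\ref{intertwine}(1) applies.
\end{proof}

\section{Rokhlin towers}

Let $\beta:G\curvearrowright B$ be an action on a separable algebra. A tower supported on $L$ has the form $E=h\pi$, where $h=E(1)$ and $\pi$ is its supporting homomorphism. We write $f(E)=f(h)\pi$ for $f\in C_0(0,1]$. For $x\in C_b(G,B)$, let $E[x]$ be the image of $x|_L$ under
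\[
C(L)\ox B\to F(B)\ox_{\max}B\to B_{\infty,\beta}.
\]
Then $E[x]E[y]=hE[xy]$, and $E[b]=hb$ for constant functions. Put $(g\cdot x)(s)=\beta_g(x(g^{-1}s))$.

\begin{lem}\label{tensor}
There is a function $\eta$ with $\eta(\eps)\to0$ as $\eps\to0$ such that every $(K,\eps)$-tower satisfies $\|\beta_g(E[x])-E[g\cdot x]\|\le\eta(\eps)\|x\|$ for $g\in K$.
\end{lem}

\begin{proof}
We compare two order zero maps $E=h\pi$ and $E'=h'\pi'$ on a commutative algebra, with $\|E-E'\|\le\eps$. Passing to biduals, we may assume $x=\sum_lp_l\ox b_l$ for a finite partition of unity by projections. The element $T=\sum_lE(p_l)E'(p_l)$ is the average of $E(u)E'(u^*)$ over the unitaries $u$ in the span of the $p_l$. So it is within $\eps$ of both $h^2$ and $h'^2$. Since $\pi[x]T=T\pi'[x]$, we get $\|h^2\pi[x]-h'^2\pi'[x]\|\le2\eps\|x\|$. Multiply the two terms by $h(h^2+t)^{-1}$ and $h'(h'^2+t)^{-1}$ respectively, and let first $\eps$ and then $t$ tend to zero.
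\end{proof}

The two colours $k$ and $1-k$ below are modelled on \cite{BBSTWW}.

\begin{prop}\label{two}
Suppose that $\beta$ absorbs $\id_\Q$. Suppose there is $d$ such that, for all $(K,\eps)$, there are $(K,\eps)$-towers $E_0,\dots,E_d$ and $(K,\eps)$-invariant contractions $x_i\in F(B)$ with $\|1-\sum_ix_i^*E_i(1)x_i\|\le\eps$. Then for all $(K,\eps)$ there are a unital copy of $\Q$ in $F(B)^\beta$ and $(K,\eps)$-towers $E_0,E_1$ with
\[
\|E_0(1)-k\|\le\eps,\qquad\|E_1(1)-(1-k)\|\le\eps .
\]
\end{prop}

\begin{proof}
As $1-k$ is approximately unitarily equivalent to $k$ in $\Q$, it suffices to find $E_0$. Let $\mathcal D$ consist of the bounded sequences in $F(B)$ that become invariant uniformly on compact sets, modulo null sequences. Call $h\in\mathcal D$ a \emph{height} if $h=(E_n(1))$ for $(K_n,\eps_n)$-towers, where $\eps_n\to0$ and the $K_n$ exhaust $G$.

By reindexing in each coordinate, we may adjoin a copy of any separable part of $\mathcal D$, along with its towers, that commutes with everything chosen before. The same holds for $\Q$. Unitary conjugates of heights are heights, and so are sums of heights with orthogonal towers. Suppose that a commuting self-adjoint tuple $y$ commutes with the towers of $h$. If $f$ is continuous and $[0,1]$-valued, with $f(0,\cdot)=0$, then $f(h,y)$ is a height by polynomial approximation.

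Placing the given towers on the diagonal of $M_{d+1}\subset\Q$ produces a full height $h$. After functional calculus, $ha=a$ for some full $a\ge0$. In the Cuntz semigroup, $[1-h]+[a]\le[1]\le r[a]$ for some $r$. Hence $(r+1)[1-h]\le r[1]$.

Adjoin commuting copies $h_1,\dots,h_m$ of $h$, together with the elements witnessing this inequality. Adjoin also a copy of $\Q$, with Lebesgue element $t$. For small $\delta>0$ put $\chi(s)=\min\{1,s_+/\delta\}$ and
\[
h'=\sum_i\chi(h_i-t)\prod_{l<i}\chi(t-h_l),\qquad
a'=\sum_i\chi(h_i-t-\delta)\prod_{l<i}\chi(t-h_l-\delta).
\]
The summands of $h'$ are orthogonal heights, so $h'$ is a height. The element $a'$ is full, and $h'a'=a'$. On the joint spectrum, $a'>0$ outside the set where $\prod_i(1-h_i)>0$ or some $|h_i-t|\le\delta$. Every normalized lower semicontinuous dimension function gives that set measure at most $(r/(r+1))^m+2m\delta$. Given $N$, we can thus choose $m$ and $\delta$ so that comparison yields $N[1-h']\le[a']$.

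As $a'\perp1-h'$, there is a homomorphism $C_0(0,1]\ox M_{N+1}\to\mathcal D$ sending $\id_{(0,1]}\ox e_{00}$ to $(1-h'-1/N)_+$. Let $\Delta=\operatorname{diag}(1/N,2/N,\dots,1)$, in a new copy of $\Q$. Up to $1/N$, the height $h'\Delta$ is the image of the matrix path
\[
s\mapsto\operatorname{diag}(1-s,1,\dots,1)\ox\Delta .
\]
Only $N$ eigenvalues move, while each eigenvalue of $1\ox\Delta$ has multiplicity $N+1$. So the ordered eigenvalue list stays within $1/N$ of its initial value. Hence a unitary path starting at $1$ conjugates this path to within $2/N$ of $1\ox\Delta$. We obtain a height within $3/N$ of $\Delta$. Since $\Delta$ is within $2/N$ of a unitary conjugate of $k$, the claim follows.
\end{proof}

By a \emph{correspondence} we mean an equivariant Hilbert module with a non-degenerate equivariant left action. Write $H\prec H'$ if $H$ is weakly contained in $H'$. This means that the coefficients $\langle\xi_l,a\,g\xi_m\rangle$ of any finite tuple in $H$ are approximated by those of tuples in $H'^{\oplus\infty}$, uniformly for $(a,g)$ in compact subsets of $A^\dagger\times G$. The next lemma plays the role of \cite[Lemma 3.16]{GS}. Its hypothesis concerns the domain only, which will allow a corona algebra as codomain.

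\begin{lem}\label{weak}
Suppose that $A$ is separable and $\alpha\ox\id_\W$ has finite Rokhlin dimension. Let $H,H'$ be correspondences from $A$ to any $G$-algebra $(D,\delta)$. If $H\prec H'$ after forgetting the actions, then $H\prec H'$.
\end{lem}

\begin{proof}
Let $(V,\pi)$ and $(V',\pi')$ be non-zero separable unitary representations of $G$, and put $P=A\ox\W$. Choose an isometry $T:V\to V'^{\oplus\infty}$ and put $T_s=\pi'(s)T\pi(s)^*$. Take towers with $\sum_iE_i(1)$ close to $1$. To $\xi\in V\ox P$ assign the vector with components $E_i^{1/2}[s\mapsto(T_s\ox1)\xi]$. This assignment commutes with the left action of $P$ and almost preserves inner products. It is almost equivariant by the estimate of Lemma~\ref{tensor}, applied with matrix coefficients. Choosing representatives shows $V\ox P\prec V'\ox P$.

Applying a state of $\W$ gives $V\ox A\prec V'\ox A$. Tensoring over $A$, we conclude that $H\prec L^2(G)\ox H$ and $L^2(G)\ox H'\prec H'$.

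It remains to see that $L^2(G)\ox H\prec L^2(G)\ox H'$. The vectors $s\mapsto f(s)\,s\xi$, with $f\in C_c(G)$ and $\xi\in H$, span a dense subspace. The coefficient of two such vectors is
\[
\int_G\overline{f_1(s)}\,f_2(g^{-1}s)\,\delta_s\big(\langle\xi_1,\alpha_s^{-1}(a)\xi_2\rangle\big)\,ds .
\]
It depends only on non-equivariant coefficients of $\xi_1,\xi_2$ over a compact subset of $A$, so the assumption applies.
\end{proof}

\begin{ex}\label{examples}
(1) For compact $G$, the equivariant order zero maps $C(G)\to F(B)$ of \cite{Gar} are towers. For $G=\mathbb Z^k$ or $\mathbb R^k$, the usual definitions give, for arbitrarily large $M$, boundedly many equivariant order zero maps on $C(G/M\mathbb Z^k)$ whose values at $1$ sum to $1$. Cut them by a slowly varying partition of unity subordinate to $2^k$ boxes, and lift each box to $G$. This produces towers in our sense.

(2) Let $G$ be exact, and let $\beta$ be an amenable, isometrically shift-absorbing action on a Kirchberg algebra $B$. By \cite[Theorems 3.13 and 6.2]{GS}, $\beta\ox\id_\W$ is stably cocycle conjugate to an infinite tensor power of an amenable, isometrically shift-absorbing action on $\Ot$. So $F(B\ox\W)$ contains commuting unital copies of this $\Ot$ and of the quasi-free $\Oi\supset\K(L^2(G))$.

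An almost invariant unit vector $\zeta\in C_c(G,\Ot)$ then defines an almost invariant isometry $x$. Choose $\chi\in C_c(G)$ with values in $[0,1]$ that is almost invariant in norm and equals $1$ on the support of $\zeta$. Let $e$ be the class of an asymptotically invariant approximate unit of $\K(L^2(G))$ that is quasicentral for $C_0(G)$. After reindexing, $E(f)=e\chi f$ is a tower with $E(1)x=x$. Proposition~\ref{two} shows that $\beta\ox\id_\W$ has finite Rokhlin dimension.
\end{ex}

\section{Existence and uniqueness after tensoring with $\W$}

Given equivariant homomorphisms $\theta_0,\theta_1:S\to B_{\infty,\beta}$, consider the invariant elements of $M_2(B_{\infty,\beta}^\dagger)$ that commute with $(\theta_0\oplus\theta_1)(S)$. Let $D(\theta_0,\theta_1)$ be their quotient by the annihilator of $(\theta_0\oplus\theta_1)(S)$, and let $e_0,e_1$ be its diagonal projections. By Corollary~\ref{almost},
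\begin{equation}\label{criterion}
e_0,e_1\text{ almost equivalent}\quad\Longrightarrow\quad\theta_0\ox\id_\W\approx\theta_1\ox\id_\W .
\end{equation}

\begin{lem}\label{upgrade}
Suppose that $\beta$ absorbs $\id_\Q$ and has finite Rokhlin dimension. Let $S$ be separable. If two equivariant homomorphisms $\theta_0,\theta_1:S\to B_{\infty,\beta}$ are plainly equivalent, then $\theta_0\ox\id_\W\approx\theta_1\ox\id_\W$.
\end{lem}

\begin{proof}
Let the contractions $v_n\in B$ represent an element of $B_\infty$ that carries $\theta_0$ to $\theta_1$. Take a tower $E$ from Proposition~\ref{two} with $E(1)$ close to $k$, and put $V_n=E[s\mapsto\beta_s(v_n)]$. The function in brackets is fixed by $G$, so $V_n$ is almost invariant by Lemma~\ref{tensor}.

Since the $\theta_i$ are equivariant, $(\beta_s(v_n))_n$ implements the same equivalence, uniformly for $s$ in the support of $E$. For large $n$, therefore, $V_n$ almost intertwines the $n$-th coordinates of $\theta_0$ and $\theta_1$ on a given finite set. On these coordinates, $V_n^*V_n$ and $V_nV_n^*$ respectively act almost as $k^2$. The copy of $\Q$ is invariant and commutes with $B$.

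Let the tower improve slowly with $n$, and choose late representatives of $V_n$ and of $\Q$. We obtain a unital copy of $\Q$ in $D(\theta_0,\theta_1)$ that commutes with $e_0,e_1$, and an element $V$ with $V^*V=k^2e_0$ and $VV^*=k^2e_1$. As $q_\lambda\precsim k$ for every $\lambda<1$, the projections $e_0,e_1$ are almost equivalent. Apply \eqref{criterion}.
\end{proof}

Fix an identification $\W=\W\ox\W$. Call a map $A\ox\W\to B\ox\W$ \emph{standard} if it has the form $\theta\ox\id_\W$ for a non-degenerate equivariant homomorphism $\theta$.

\begin{thm}\label{Wclass}
Let $A$ and $B$ be separable, nuclear and $G$-stable, and suppose that $\alpha\ox\id_\W$ and $\beta\ox\id_\W$ have finite Rokhlin dimension. Every equivariant isomorphism $\gamma:T(B)\to T(A)$ is induced by a standard conjugacy $A\ox\W\to B\ox\W$. Any two standard maps inducing $\gamma$ are related by $\approx$.
\end{thm}

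\begin{proof}
Uniqueness follows from Theorem~\ref{plain} and Lemma~\ref{upgrade}. Put $P=A\ox\W$ and $P'=B\ox\W$. It is enough to construct a cocycle morphism $P\to P'$ inducing $\gamma$. Indeed, we can do the same for $\gamma^{-1}$, straighten both maps, tensor with $\id_\W$, and apply uniqueness and Remark~\ref{intertwine}(1). One more tensor factor makes the resulting conjugacy standard.

Let $\omega:P\to P'$ be an isomorphism inducing $\gamma$. Each $\omega_s=\beta_s\omega\alpha_s^{-1}$ also induces $\gamma$, so $\omega^{-1}\omega_s$ is approximately inner. For compact $L\subseteq G$, these automorphisms define an automorphism $\zeta$ of $C(L)\ox P$. For $a\ge0$, the element $\zeta(a)$ is a limit of sums $\sum_if_iu_iau_i^*$, where $(f_i)$ is a partition of unity on $L$ and the $u_i$ are unitaries. Hence $\sigma\zeta\le\sigma$ for every lower semicontinuous trace $\sigma$. The same holds for $\zeta^{-1}$, so $\zeta$ fixes all traces. By Theorem~\ref{plain}, it is approximately inner.

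Take towers $E_0,E_1$ as in Proposition~\ref{two}, and write $\check f(t)=f(1-t)$. The formulas
\[
f\ox a\mapsto f(E_0)[s\mapsto\omega_s(a)],\qquad f\ox a\mapsto\check f(E_1)[s\mapsto\omega_s(a)]
\]
define homomorphisms on $C_0(0,1]\ox P$ and on $C_0[0,1)\ox P$. They are almost equivariant by Lemma~\ref{tensor}. By the previous paragraph, they are plainly equivalent to the maps obtained by replacing $\omega_s$ with $\omega$. A diagonal argument gives a unital copy of $\Q$ in $F(P')$ and equivariant homomorphisms $\Theta_0,\Theta_1$ from these two cones into $P'_{\infty,\beta}$. Each is plainly equivalent to the corresponding restriction of $f\ox a\mapsto f(k)\omega(a)$.

We now join the two cones, in the spirit of \cite{TWW}. By Lemma~\ref{upgrade}, the restrictions of $\Theta_0\ox\id_\W$ and $\Theta_1\ox\id_\W$ to $C_0(0,1)\ox P\ox\W$ are intertwined by an invariant contraction. Using it in the off-diagonal entries, we obtain an equivariant homomorphism
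\[
\Theta:N\ox P\ox\W\to M_2(P'\ox\W)_{\infty,\beta},\qquad
N=\begin{pmatrix}C_0(0,1]&C_0(0,1)\\C_0(0,1)&C_0[0,1)\end{pmatrix}.
\]
Let $p\in N$ be the projection onto the vector $(\sqrt t,\sqrt{1-t})$, and put $\theta=\Theta(p\ox\cdot)$.

Forget the actions for a moment and work in $D(\theta,\omega\ox\id_\W)$. If $f\in C[0,1]_+$ vanishes at an endpoint, then $fp$ is equivalent in $N$ to the element $f$ of a diagonal corner. So the element under $e_0$ defined by $fp$ is Cuntz equivalent to $f(k)e_1$. For all $\eps>0$ this gives
\[
[ke_1]\le[e_0]\le[ke_1]+[(\eps-k)_+e_1].
\]
Thus $e_0$ and $e_1$ are almost equivalent. By \eqref{criterion}, $\theta\ox\id_\W$ is plainly equivalent to the constant map $\omega\ox\id_{\W\ox\W}$.

The same then holds for every reindexing of $\theta\ox\id_\W$. By Lemma~\ref{upgrade}, $\theta\ox\id_{\W\ox\W}$ satisfies the hypothesis of Remark~\ref{intertwine}(2). We get a cocycle morphism that is plainly equivalent to $\omega\ox\id$, and so induces $\gamma$. Absorbing $M_2$ and the extra copies of $\W$ finishes the proof.
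\end{proof}

We also need a Weyl--von Neumann type statement.

\begin{lem}\label{WvN}
Let $A$ and $(E,\delta)$ be separable and $G$-stable. Let $\theta\approx\theta':A\ox\W\to E$ be non-degenerate and equivariant. Put $\pi=\theta(\cdot\ox1)$ and $\pi'=\theta'(\cdot\ox1)$. Then the induced maps $A\to\mathcal C(E)$ are conjugate by an invariant unitary of $\mathcal C(E)$.
\end{lem}

\begin{proof}
Let a finite set $\mathcal F\subset A$, a compact set $K\subseteq G$, an element $c\in A\ox\W$ and $\eps>0$ be given. Let $z\in C(\mathbb T)$ be the generator. Apply Lemma~\ref{nilpotent} to $e\ox z$, with $e$ far out in an approximate unit of $\W$. This gives a unitary path in $1+\W\ox C(\mathbb T)$ from $1$ to a unitary that acts almost as $z$ on a prescribed finite subset of $\W$. Evaluate the path, by functional calculus, at an almost invariant element far out in an approximate unit of $A$. The result is a unitary $s\in1+A\ox\W\ox C(\mathbb T)$ that is almost invariant, almost commutes with $\mathcal F$, and has $s(c\ox1)$ close to $c\ox z$.

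Approximate $s-1$ by a finite sum $\sum_ly_l\ox z^l$. Let $w\in\M(E)$ be a unitary that is sufficiently invariant and commutes well enough with $\theta(A\ox\W)$. Substituting $w$ for $z$ and taking the unitary part gives a $(K,\eps)$-invariant unitary $v\in1+E$ with
\begin{equation}\label{correct}
\max_{a\in\mathcal F}\|[v,\pi(a)]\|<\eps,\quad\|(v-w)\theta(c)\|<\eps,\quad\Big\|v-1-\sum_l\theta(y_l)w^l\Big\|<\eps .
\end{equation}
The $y_l$ do not depend on $w$.

Fix a dense sequence $(x_i)$ in the unit ball of $E$, and a sequence of unitaries that carries $\theta$ to $\theta'$ as in Remark~\ref{intertwine}. We apply the above with $\eps=2^{-n}$, exhausting sets $\mathcal F_n,K_n$, and positive contractions $c_n$. We choose a subsequence $(u_n)$ of the unitaries and obtain $v_n$ from $w_n=u_{n+1}^*u_n$. Put $V_n=v_{n-1}\cdots v_1$.

The order of choices at stage $n$ is as follows. First choose $c_n$ so that, for $i\le n$, $\theta(c_n)$ fixes $V_{n-1}x_i$ and $\theta'(c_n)$ fixes $x_i$ up to $2^{-n}$. Require also $\sum_l\|(1-c_n)y_l\|<2^{-n}$ for the $y_l$ of stage $n-1$. Next choose $u_n$ so far out that it carries $\theta(c_n)$ to within $2^{-n}$ of $\theta'(c_n)$, and so that every later choice of $u_{n+1}$ makes $w_n$ admissible. This determines $v_{n-1}$.

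By the last estimate in \eqref{correct}, $\theta(c_n)$ fixes both $V_nx_i$ and $u_n^*x_i$ up to $O(2^{-n})$. For $U_n=u_nV_n$ we have
\[
\|(U_{n+1}-U_n)x_i\|=\|(v_n-w_n)V_nx_i\|,\qquad\|(U_{n+1}-U_n)^*x_i\|=\|(v_n-w_n)u_n^*x_i\| .
\]
Both are $O(2^{-n})$, so $U_n$ converges strictly to a unitary $U$. The sequences $V_n^*\pi(a)V_n$ and $V_n^*\delta_g(V_n)$ converge in norm, the latter uniformly on compact sets. Their limits lie in $\pi(a)+E$ and $1+E$. Writing $V_n=u_n^*U_n$ identifies these limits as $U^*\pi'(a)U$ and $U^*\delta_g(U)$. So the image of $U$ has the required properties.
\end{proof}

\section{Existence and uniqueness after tensoring with $\Oi$}

In this section $A$ and $B$ are as in Theorem~\ref{Wclass}, $X$ is the primitive ideal space of $A$, and $S=A\ox\Oi$. The arguments adapt the proofs of \cite[Theorems 5.5 and 5.7]{GS}.

\begin{rem}\label{absorb}
Let $D$ and $\mathfrak C$ be as in Remark~\ref{KK}, with domain $S$. By nuclearity and \cite[Theorem 3.3]{G20}, an $X$-full homomorphism approximately dominates every completely positive map that respects the ideals. By Lemma~\ref{weak}, an equivariant $X$-full homomorphism therefore weakly contains the non-degenerate part of each element of $\mathfrak C$.

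Suppose $\theta:S\to D$ is equivariant and $X$-full, and commutes with a unital invariant copy of $\Ot$ in $\M(D)$. By separability, choose a cocycle representation $(0,\mathbf x)$ that weakly contains all those with zero homomorphism. Then $\theta\oplus(0,\mathbf x)$ weakly contains every $(\psi,\mathbf v)\in\mathfrak C$. To see this, split a vector $b$ into $\psi(e)b$ and $(1-\psi(e)^2)^{1/2}b$, with $e$ in an almost invariant approximate unit. Infinite repeats absorb whatever they weakly contain \cite{GS25}. Hence
\[
\Theta=\theta^\infty\oplus(0,\mathbf x)^\infty
\]
is absorbing in $\mathfrak C$.

The summand $\theta^\infty$ commutes with a non-degenerate invariant copy of $\Ot\ox\K$. Let $q$ be the projection onto all copies of $\theta$ but the first. By \cite[Lemma 5.1]{GS}, there is a norm-continuous path of invariant unitaries $u_t$, starting at $1$ and commuting with $\Theta$, such that $u_t^*qu_t\to0$ strictly and $u_tb$ converges for every $b\in D$.
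\end{rem}

\begin{thm}\label{Ounique}
Let $D=D(X)$ be separable, and let $\varphi,\psi:S\to D$ be equivariant and $X$-full. If they have the same class in $KK^G(X;S,D)$, then they are asymptotically equivalent.
\end{thm}

\begin{proof}
Replace $D$ by the full hereditary subalgebra of $M_2(D)$ generated by the image of $\varphi\oplus\psi$, and view $\varphi,\psi$ as maps into its two corners. Then $\varphi+\psi$ is non-degenerate, so $D\cong D\ox\K$ equivariantly. The first-factor embedding $S\to S\ox\Oi\cong S$ is asymptotically equivalent to the identity. So we may assume that $\varphi$ and $\psi$ commute with a unital invariant copy of $\Oi$ in $\M(D)$. A non-degenerate embedding $\Ot\ox\K\to\Oi\ox\K$, followed by $\varphi+\psi$, gives a non-degenerate map $\theta$ as in Remark~\ref{absorb}.

Both $\varphi$ and $\psi$ weakly contain $\theta$. Thanks to the commuting $\Oi$, they approximately $1$-dominate it. By \cite[Lemma 2.8]{GS}, they are asymptotically equivalent to $\varphi\oplus\theta$ and $\psi\oplus\theta$ respectively.

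By \cite[Theorem C]{Sz26}, a unitary path $w_t\in1+D$ asymptotically conjugates $\varphi\oplus\Theta$ to $\psi\oplus\Theta$. So does $z_t=u_tw_tu_t^*$. If $u_t$ is run fast enough, then $q(z_t-1)\to0$ and $(z_t-1)q\to0$. Compressing $z_t$ to the first two summands gives an asymptotic equivalence between $\varphi\oplus\theta$ and $\psi\oplus\theta$.
\end{proof}

\begin{thm}\label{Oclass}
Suppose that $A\ox\W$ and $B\ox\W$ are conjugate over $X$. For every invertible $\kappa\in KK^G(X;A,B)$, the class $\kappa\ox\id_{\Oi}$ is represented by a conjugacy $A\ox\Oi\to B\ox\Oi$ over $X$.
\end{thm}

\begin{proof}
Put $D=B\ox\Oi$. By (W1), $A\ox\Ot$ and $B\ox\Ot$ are conjugate over $X$. This provides a map $\theta:S\to D$ as in Remark~\ref{absorb}, and its class is zero. As $\Theta$ is absorbing, the given class is represented by a Cuntz pair $((\psi,\mathbf v),\Theta)$ in $\mathfrak C$.

The two members of the pair differ by elements of $D$. Hence $\operatorname{Ad}(u_t)\circ(\psi,\mathbf v)$ converges in norm, pointwise on $S$ and uniformly on compact subsets of $G$. The limit forms a homotopic pair with $\Theta$, and it agrees with $\Theta$ on the range of $q$. On the complement it is a cocycle representation $(\varphi,\mathbf u)$ that differs from $\theta\oplus(0,\mathbf x)^\infty$ by elements of $D$. So $(\varphi,\mathbf u)$ is a cocycle morphism that respects the ideals and has the given class. Add $\theta$ to make it $X$-full, and straighten.

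Do the same for $\kappa^{-1}$. By Theorem~\ref{Ounique}, both compositions are asymptotically equivalent to the identity. Remark~\ref{intertwine}(1) finishes the proof.
\end{proof}

\section{The classification theorem and its consequences}

We first complete the definition of the invariant. By (W4), $\W\ox1$ is full in the corona of $\W\ox\W$. So $\T_\alpha(U)\subseteq\mathcal C(A\ox\W\ox\W)$ is also generated by $A(U)\ox\W\ox1$. Consequently, a standard conjugacy $\omega$ inducing $\gamma$ gives an isomorphism $\bar\omega:\T_\alpha\to\T_\beta$ over $X$. We put
\[
\gamma_*\ch_\alpha=\ch_\alpha\ox[\bar\omega].
\]
By Theorem~\ref{Wclass} and Lemma~\ref{WvN}, such an $\omega$ exists and the class does not depend on its choice.

The next lemma is an equivariant form of a familiar argument for corona algebras; compare \cite{PW}.

\begin{lem}\label{fold}
Let $S$ and $(E,\delta)$ be separable, and let $\varphi,\psi:S\to\mathcal C(E)$ be asymptotically equivalent. Then an invariant contraction $v\in\mathcal C(E)$ satisfies $v^*\varphi(\cdot)v=\psi$ and $v\psi(\cdot)v^*=\varphi$.
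\end{lem}

\begin{proof}
Sample the implementing path at times $t_n\to\infty$ so that consecutive differences tend to zero. Lift the samples to contractions $y_n$ with continuous orbit maps. Let $a_i,b_i$ be lifts of the images under $\varphi,\psi$ of a dense sequence in $S$. Choose compact sets $K_n$ exhausting $G$. Let $R_n$ consist of the elements
\[
y_{n\pm1}-y_n,\qquad y_n^*a_iy_n-b_i,\qquad y_nb_iy_n^*-a_i,\qquad\delta_g(y_n)-y_n
\]
and their adjoints, for $i\le n$ and $g\in K_n$.

Kasparov's lemma \cite[Lemma 1.18]{GS} gives an approximate unit $(e_n)$ of $E$, with $e_0=0$ and $e_{n+1}e_n=e_n$, for which $f_n=(e_n-e_{n-1})^{1/2}$ has the following properties for $n\ge2$, each up to $2^{-n}$. It is $K_n$-invariant. It commutes with $a_i,b_i,y_i$ for $i\le n+1$. For $r\in R_n$, the norm $\|f_nr\|$ is at most the norm of $r$ modulo $E$.

Put $V=\sum_nf_ny_nf_n$. Since $f_nf_m=0$ for $|n-m|\ge2$, we have modulo $E$
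\[
V^*a_iV\equiv\sum_nf_ny_n^*a_iy_nf_n\equiv b_i .
\]
In the same way $Vb_iV^*\equiv a_i$. Also $\delta_g(V)-V$ is the sum of a series in $E$ that converges in norm, uniformly on compact sets. Let $v$ be the image of $V$.
\end{proof}

The following is our main theorem. It contains Theorem~\ref{D}.

\begin{thm}\label{main}
Let $\alpha:G\curvearrowright A$ and $\beta:G\curvearrowright B$ be equivariantly $\Z$-stable actions on separable nuclear C*-algebras. Suppose that $\alpha\ox\id_\W$ and $\beta\ox\id_\W$ have finite Rokhlin dimension. Call $(\gamma,\kappa)$ \emph{compatible} if $\gamma:T(B)\to T(A)$ is an equivariant isomorphism, $\kappa\in KK^G(X;A,B)$ is invertible, and the $G$-stabilizations satisfy $\gamma_*\ch_\alpha=\kappa\ox\ch_\beta$.
\begin{enumerate}
\item Every cocycle conjugacy induces a compatible pair.
\item If $A$ and $B$ are stable and $(\gamma,\kappa)$ is compatible, then there is a cocycle conjugacy that induces $\gamma$ and agrees with $\kappa$ on the $K$-theory of every ideal.
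\item If $A$ and $B$ are unital and $(\gamma,\kappa)$ is compatible with $\kappa_*[1_A]=[1_B]$ in $K_0(B)$, then the same conclusion holds.
\end{enumerate}
\end{thm}

\begin{proof}
For (1) and (2) we may assume that the actions are $G$-stable. For (1), straighten the cocycle conjugacy to a conjugacy $\varphi$ and use $\omega=\varphi\ox\id_\W$.

For (2), Theorem~\ref{Wclass} gives a standard conjugacy $\omega$ from $A\ox\W$ onto $E=B\ox\W$ that induces $\gamma$. Theorem~\ref{Oclass} gives a conjugacy $\kappa'$ from $S=A\ox\Oi$ onto $B\ox\Oi$ that represents $\kappa\ox\id$. Let $\mathsf b_\alpha:S\to\T_\alpha$ and $\mathsf b_\beta:B\ox\Oi\to\T_\beta$ be the Busby invariants of $A\ox\Y$ and $B\ox\Y$. The maps
\[
\varphi=\bar\omega\circ\mathsf b_\alpha,\qquad\psi=\mathsf b_\beta\circ\kappa'
\]
from $S$ to $\T_\beta$ are equivariant and $X$-full. Along the $KK^G(X)$-equivalence $A\to S$, their classes restrict to $\gamma_*\ch_\alpha$ and $\kappa\ox\ch_\beta$. So their classes agree.

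They already agree in a separable invariant subalgebra $D\subseteq\T_\beta$. Fix a countable basis of $X$ that is closed under finite unions. By enlarging $D$ countably often, we arrange that $\varphi(S(U))$ and $\psi(S(U))$ each generate $D\cap\T_\beta(U)$ as an ideal of $D$, for $U$ in this basis. Increasing unions give the same for all $U$. Theorem~\ref{Ounique} and Lemma~\ref{fold} now provide an invariant contraction $v$ for which
\[
\Lambda\begin{pmatrix}a&b\\c&d\end{pmatrix}=\begin{pmatrix}\varphi(a)&\varphi(b)v\\v^*\varphi(c)&\psi(d)\end{pmatrix}
\]
defines an equivariant homomorphism $M_2(S)\to M_2(\mathcal C(E))$.

The extension of $M_2(S)$ by $M_2(E)$ with Busby invariant $\Lambda$ contains $A\ox\Y$ and $B\ox\Y$ as complementary full invariant corners. Straightening this Morita equivalence gives a conjugacy $\Phi:A\ox\Y\to B\ox\Y$ with $\Phi(A\ox\W)=B\ox\W$. Up to unitary multipliers, it induces $\omega$ on the ideal and $\kappa'$ on the quotient. By Theorem~\ref{cancel}, $(\id\ox j)\Phi(\cdot\ox1)$ is plainly equivalent to a conjugacy $A\to B\ox\Z\cong B$.

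It remains to identify its invariants. An ideal of an extension is determined by its intersection with the ideal and its image in the quotient. Hence $\Phi(A(U)\ox\Y)=B(U)\ox\Y$. The unital maps $\mathbb C\to\Y$, $\Y\to\Oi$ and $j$ are $KK$-equivalences, so the induced maps on $K$-theory are those of $\kappa$. For $\sigma\in T(B)$, the trace $\sigma\ox\tau$ on $B\ox\Y$ is the smallest extension of its restriction to $B\ox\W$. The same is true for $A$. Therefore $(\sigma\ox\tau)\Phi=\gamma(\sigma)\ox\tau$, and the conjugacy induces $\gamma$.

For (3), apply (2) to $\alpha\ox\id_\K$ and $\beta\ox\id_\K$. The image of $1_A\ox e_{11}$ is a full projection with the $K_0$-class of $1_B\ox e_{11}$. Full projections cancel in $\Z$-stable algebras \cite{Jiang}, so after a unitary perturbation the two projections are equal. The cocycle then commutes with this projection, and we restrict to the corner.
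\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Tensoring with $\Z_0$ changes neither the trace cone nor the $KK^G(X)$-class, and it produces equivariantly $\Z$-stable actions. By Theorem~\ref{main}, it suffices to show that the Chern character of $\alpha\ox\id_{\Z_0}$ vanishes.

By (W1) and (W4), the map defining it factors over $X$ through $\id_A\ox c$, where $c:\Z_0\to\M(\Z_0\ox\W)\cong\M(\W)$ is given by $c(x)=x\ox1$. Since $\Z_0$ is $KK$-equivalent to $\mathbb C$, the class of $c$ is the image of a generator of $K_0(\Z_0)$ in $K_0(\M(\W))=\mathbb R$. This image is zero, because the trace of $\Z_0$ vanishes on $K_0(\Z_0)$.
\end{proof}

The forgetful map $KK^{\mathbb R^k}\to KK$ is bijective; see \cite[Theorem 6.14]{GS}. So Theorem~\ref{A} gives a counterpart with traces of \cite[Corollary 6.15]{GS}.

\begin{cor}
Let $\alpha$ and $\beta$ be Rokhlin actions of $\mathbb R^k$ on separable, stable, simple, nuclear C*-algebras $A$ and $B$. Then $\alpha\ox\id_{\Z_0}$ and $\beta\ox\id_{\Z_0}$ are cocycle conjugate if and only if $A$ and $B$ are $KK$-equivalent and the actions on $T(A)$ and $T(B)$ are conjugate.
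\end{cor}

The condition on Chern characters is automatic when $\gamma$ and $\kappa$ come from one map. This gives a dynamical form of Schafhauser's rigidity theorem \cite{Sch}.

\begin{cor}\label{rigid}
Let $\alpha$ and $\beta$ be as in Theorem~\ref{D}. If some cocycle morphism $A\to B$ induces an isomorphism of trace cones and a $KK^G(X)$-equivalence, then $\alpha$ and $\beta$ are cocycle conjugate.
\end{cor}

\begin{proof}
Straighten it to a map $\varphi$. Then $\varphi\ox\id_\W$ is standard, so by Theorem~\ref{Wclass} it is related by $\approx$ to a standard conjugacy. Lemma~\ref{WvN} gives $T(\varphi)_*\ch_\alpha=[\varphi]\ox\ch_\beta$.
\end{proof}

\begin{cor}
Let $\alpha$ and $\beta$ be as in Theorem~\ref{D}.
\begin{enumerate}
\item If $A$ and $B$ have real rank zero and are equivariantly homotopy equivalent, then $\alpha$ and $\beta$ are cocycle conjugate.
\item Suppose that $G$ has the Haagerup property and no non-trivial compact subgroup. Suppose that $A$ is simple and absorbs a strongly self-absorbing algebra $\mathcal D$. Then $\alpha$ is cocycle conjugate to $\alpha\ox\delta$ for every action $\delta:G\curvearrowright\mathcal D$.
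\end{enumerate}
\end{cor}

\begin{proof}
In real rank zero, ideals and traces are determined by projections, so homotopies of homomorphisms preserve them. An equivariant homotopy equivalence therefore satisfies the hypothesis of Corollary~\ref{rigid}. This proves (1).

In (2), the map $\id_A\ox1_{\mathcal D}$ is a $KK$-equivalence and induces an isomorphism of trace cones. By \cite[Theorem 8.5]{MN} it is a $KK^G$-equivalence. Corollary~\ref{rigid} applies again.
\end{proof}

\end{document}
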